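\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{problem}{Problem}

\DeclareMathOperator{\mre}{Re}
\DeclareMathOperator{\mim}{Im}
\DeclareMathOperator{\vol}{vol}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}

\begin{document}
\title[Mean counting functions near the critical line]{Mean counting functions near the critical line and the zeros of $\zeta'$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the horizontal distribution of the zeros of the derivative of the Riemann zeta function on every mesoscopic scale. Unconditionally, the number of zeros with $\mre s>\sigma$ and $T<\mim s\leq 2T$ is asymptotic to $T/(2\pi(\sigma-1/2))$ whenever $\sigma\to1/2$ and $(\sigma-1/2)\log T\to\infty$. This is the law predicted by Mezzadri's random matrix model. The same argument proves Hejhal's conjecture on the zeros of linear combinations of $L$-functions near the critical line. Both results are obtained by comparing a weighted mean counting function with the Jessen function on the infinite torus. The main step is a stopping time argument which controls the small values of a function on one vertical line through its values on the lines to the right.
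\end{abstract}

\maketitle

\section{Introduction}
Let $f$ be a Dirichlet series with a meromorphic continuation to the plane, and let $N_f(\sigma,T)$ denote the number of its zeros $\rho=\beta+i\gamma$ with $\beta>\sigma$ and $T<\gamma\leq2T$, counted with multiplicity. We study this quantity when $\sigma$ approaches $1/2$ as $T$ grows, and we always write
\begin{equation}\label{eq:GK}
\sigma=\frac12+\frac1G=\frac12+\frac{K}{\log T}.
\end{equation}
Thus $GK=\log T$. In the \emph{mesoscopic range}, both $G$ and $K$ tend to infinity.

The most prominent example is $f=\zeta'$, whose zeros are at the heart of Levinson's method. Levinson and Montgomery \cite{LM74} proved that almost all of them satisfy $|\beta-1/2|\leq\phi(T)\log\log T/\log T$, for any function $\phi$ tending to infinity. Conrey and Ghosh \cite{CG90} showed that a positive proportion lie to the right of $1/2+K/\log T$ for each fixed $K$. Soundararajan \cite{Sound98} conjectured that $(\beta-1/2)\log T$ has a limiting distribution, and in particular that this proportion tends to $0$ as $K\to\infty$. Mezzadri's calculation \cite{Mezzadri03} for random unitary matrices predicts that it decays like $1/K$, and hence that
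\begin{equation}\label{eq:mezzadri}
N_{\zeta'}(\sigma,T)\sim\frac{T}{2\pi(\sigma-1/2)}
\end{equation}
in the mesoscopic range. The strongest result known to us is due to Lester \cite{Lester14}, who, following work of Guo \cite{Guo96}, established \eqref{eq:mezzadri} for $(\log\log T)^2\ll G\ll(\log T)^{1/3-\varepsilon}$. Our main purpose is to prove \eqref{eq:mezzadri} in the entire mesoscopic range. We work with the class of $L$-functions considered by Bombieri and Hejhal \cite{BH95}.

\begin{definition}
A family $L_1,\ldots,L_J$ is \emph{admissible} if it has the following properties.
\begin{enumerate}
\item[(a)] For $\mre s>1$ we have $L_j(s)=\prod_p\prod_{i=1}^d(1-\alpha_{i,j}(p)p^{-s})^{-1}$. The numbers $\alpha_p=\max_{i,j}|\alpha_{i,j}(p)|$ satisfy $\alpha_p\leq p^\theta$ for some $0\leq\theta<1/2$, and $\sum_{p\leq x}\alpha_p^2\ll_\varepsilon x^{1+\varepsilon}$.
\item[(b)] Each $L_j$ is an entire function of finite order divided by a polynomial with zeros on $\mre s=1$. It satisfies a functional equation of the usual type, with gamma factors $\Gamma(\lambda s+\mu)$ where $\lambda>0$ and $\mre\mu\geq0$.
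\item[(c)] There is $c_0>0$ such that each $L_j$ has $O(T^{1-c_0(\sigma-1/2)}\log T)$ zeros with $\beta>\sigma$ and $|\gamma|\leq T$, uniformly for $\sigma\geq1/2$ and $T\geq2$.
\item[(d)] The coefficients $a_j(p)=\sum_i\alpha_{i,j}(p)$ satisfy, for constants $\xi_j>0$ and $c_{j,k}$,
\[\sum_{p\leq x}\frac{a_j(p)\overline{a_k(p)}}{p}=\delta_{j,k}\,\xi_j\log\log x+c_{j,k}+O\Big(\frac1{\log x}\Big),\qquad x\geq2.\]
\end{enumerate}
\end{definition}

The density estimate (c) is due to Selberg \cite{Selberg46} for $\zeta$ and to Fujii \cite{Fujii74} for Dirichlet $L$-functions. Every family of distinct primitive Dirichlet $L$-functions, possibly including $\zeta$, is therefore admissible with $\xi_j=1$.

\begin{theorem}\label{thm:derivative}
Suppose that $L$ is admissible. For all sufficiently large $G$ and $K$,
\[N_{L'}(\sigma,T)=\frac{TG}{2\pi}\Big(1+O\big(G^{-1/6}+K^{-1/3}\big)\Big).\]
\end{theorem}

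The number of zeros of $\zeta'$ with $T<\gamma\leq2T$ is asymptotic to $(T/2\pi)\log T$, see \cite{Berndt70}. We may therefore read off the following unconditional statement.

\begin{corollary}\label{cor:proportion}
Fix a sufficiently large $K$. As $T\to\infty$, the upper and lower limits of the proportion of the zeros of $\zeta'$ with $T<\gamma\leq2T$ that satisfy $\beta>1/2+K/\log T$ are both $K^{-1}+O(K^{-4/3})$. In particular, almost all zeros satisfy $\beta\leq1/2+\phi(T)/\log T$ whenever $\phi(T)\to\infty$.
\end{corollary}

Our second example is a linear combination
\begin{equation}\label{eq:F}
F(s)=b_0+\sum_{j=1}^Jb_jL_j(s)
\end{equation}
of an admissible family. Here $b_1,\ldots,b_J$ are non-zero complex numbers, and either $J\geq2$ or $b_0\neq0$. For $J=2$, $b_0=0$ and almost all coefficients, Hejhal \cite{Hejhal00} bounded $N_F(\sigma,T)$ from above and below in the range
\begin{equation}\label{eq:hejhalrange}
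(\log T)^\delta\leq G\leq\frac{\log T}{(\log\log T)^\kappa},
\end{equation}
where $\delta>0$ and $\kappa>1$ are fixed. He conjectured that an asymptotic formula holds there for all coefficients. Lamzouri and Lee \cite{LL24} proved such a formula for general $J$ when $\log\log T\leq G\leq(\log T)^\nu$, with an exponent $\nu\asymp1/J$. Ha and Lee \cite{HL18} had treated $F=\zeta-a$ for $G=(\log T)^\nu$ with $\nu<1/13$.

Set $Z_0=0$, let $Z_1,\ldots,Z_J$ be independent centered real Gaussian variables with variances $\xi_j/2$, and define
\[\mathfrak{m}=\mathbb{E}\max_{j\,:\,b_j\neq0}Z_j>0.\]

\begin{theorem}\label{thm:hejhal}
Let $F$ be as in \eqref{eq:F} and fix $\kappa>1/2$. There is $\delta>0$ such that
\[N_F(\sigma,T)=\frac{\mathfrak{m}}{4\pi}\,\frac{TG}{\sqrt{\log G}}\Big(1+O\big((\log G)^{-\delta}\big)\Big)\]
for all sufficiently large $T$ and $G$ with $G\leq\log T/(\log\log T)^\kappa$.
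\end{theorem}

This proves Hejhal's conjecture, in a range which is wider than \eqref{eq:hejhalrange} at both ends. For $J=2$ and $b_0=0$ the constant $\mathfrak{m}/4\pi$ equals $\sqrt{\xi_1+\xi_2}/(8\pi^{3/2})$. Theorem~\ref{thm:hejhal} applies unconditionally to the Davenport--Heilbronn function and to the $a$-points of $\zeta$ for every $a\neq0$.

Our point of departure is the work of Brevig and Perfekt \cite{BP21} on Hardy spaces of Dirichlet series, which builds on that of Jessen and Tornehave \cite{JT45}. They weight each solution of $f(s)=w$ by its distance to a vertical line and take the mean. Littlewood's lemma identifies this \emph{mean counting function} with the Jessen function, and the latter is an integral over the infinite torus $\mathbb{T}^\infty$. We use the following version at finite height:
\[\mathscr{M}_f(\sigma,T)=\frac{2\pi}{T}\sum_{\substack{\beta>\sigma\\ T<\gamma\leq2T}}(\beta-\sigma)=\frac{2\pi}{T}\int_\sigma^\infty N_f(x,T)\,dx.\]
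We regard $\chi\in\mathbb{T}^\infty$ as a completely multiplicative function and denote the Haar measure by $m_\infty$. For $f=L'$ or $f=F$, the vertical limit function $f_\chi$ arises by replacing $p^{-s}$ with $\chi(p)p^{-s}$ in the Euler products. For $\sigma>1/2$ these converge for almost every $\chi$, and the \emph{Jessen function} is
\[\mathscr{J}_f(\sigma)=\int_{\mathbb{T}^\infty}\log|f_\chi(\sigma)|\,dm_\infty(\chi).\]
Let $\omega_fn_f^{-s}$ be the first non-zero term in the Dirichlet series of $f$. Such a term exists by (d).

\begin{theorem}\label{thm:mean}
Let $f=L'$ or $f=F$, and fix $\varepsilon>0$. Suppose that $G$ and $K$ are sufficiently large and, if $f=F$, that $K^4\geq\log G$. Then
\[\mathscr{M}_f(\sigma,T)=\mathscr{J}_f(\sigma)+\sigma\log n_f-\log|\omega_f|+O(K^{-1+\varepsilon}).\]
\end{theorem}

For fixed $\sigma$, results of this kind go back to Borchsenius and Jessen \cite{BJ48}, and quantitative forms are found in \cite{LL24,LLR19}. The difficulty is that $\log^-|f|$ might carry mass on a set too small to be seen in the value distribution of $f$. The same phenomenon is responsible for the exceptional set in the Frostman theorem of \cite[Sec.~4]{BP21}. Estimating this mass through moments of $\log|f|$ costs powers of $\log T$, which are unaffordable when $K$ grows slowly.

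Brevig and Perfekt control $\log^-|f|$ in terms of $\log^+|f|$ by using that the Jessen function is non-increasing. We localize this argument. If $\log^-|f|$ has a large mean over a vertical segment of length $y$, then $f$ is small along the whole parallel segment at distance $y$ to the right. On that line the value distribution of $f$ is known more accurately, so the event is rare. A Calder\'on--Zygmund decomposition whose height depends on the scale adds up these estimates with no loss of $\log T$.

\subsection*{Organization}
Section~\ref{sec:prelim} contains Littlewood's lemma and an approximation by Dirichlet polynomials. In Section~\ref{sec:values} we compare the value distribution on a vertical line with that on $\mathbb{T}^\infty$. The stopping time argument is presented in Section~\ref{sec:stopping}, and Theorem~\ref{thm:mean} is proved in Section~\ref{sec:mean}. In Section~\ref{sec:jessen} we compute the Jessen function near the critical line and deduce Theorems~\ref{thm:derivative} and \ref{thm:hejhal}. Section~\ref{sec:further} contains a further consequence and two open problems.

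\section{Preliminaries and approximation by Dirichlet polynomials}\label{sec:prelim}
We fix a small $\varepsilon>0$ and assume that $G\geq G_0$ and $K\geq K_0$. The large constant $G_0$ depends only on the admissible family. The constant $K_0$ and all implied constants may also depend on $\varepsilon$ and on the $b_j$, except that a constant in an exponent $O(\varepsilon)$ depends only on $J$. The letters $c$ and $C$ denote positive constants which may change from line to line. Note that $T\geq e^{2K}$. We write $x^+=\max(x,0)$ and $\langle z,u\rangle=\sum_jz_j\overline{u_j}$.

Write $\log L_j(s)=\sum_na_j(n)n^{-s}$ and $\ba(n)=(a_1(n),\ldots,a_J(n))$. These coefficients are supported on prime powers. With $r_p=\alpha_pp^{-1/2}\leq p^{\theta-1/2}$, properties (a) and (d) give
\begin{equation}\label{eq:rp}
\frac{|\ba(p^k)|}{p^{k/2}}\ll r_p^k,\qquad\sum_pr_p^3(\log p)^3<\infty,\qquad\sum_{x\leq n<x^2}\frac{|\ba(n)|^2}{n}\ll1.
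\end{equation}
Let $\mathfrak{q}(u)=\frac14\sum_j\xi_j|u_j|^2$. By (d) and partial summation, there is a Hermitian form $\mathfrak{q}_1$ such that
\begin{align}
\sum_p|\langle\ba(p),u\rangle|^2p^{-2\sigma}&=4\mathfrak{q}(u)\log G+\mathfrak{q}_1(u)+O(|u|^2G^{-1/2}),\label{eq:variance0}\\
\sum_p|a_j(p)|^2(\log p)^2p^{-2\sigma}&=\xi_jG^2/4+O(G).\label{eq:variance1}
\end{align}

We pass between vertical lines and $\mathbb{T}^\infty$ as follows. If $\sum|\pi_{m,n}|\leq T^{1/4}$ and $I$ is $[T,2T]$ or $[T/2,3T]$, then termwise integration gives
\begin{equation}\label{eq:transfer}
\frac1{|I|}\int_I\sum_{m,n\leq T^{1/4}}\pi_{m,n}\Big(\frac mn\Big)^{-it}dt=\int_{\mathbb{T}^\infty}\sum_{m,n\leq T^{1/4}}\pi_{m,n}\chi(m)\overline{\chi(n)}\,dm_\infty+O(T^{-1/2}).
\end{equation}

By (b), the functions $L_j$, $L_j'$ and $F$ grow polynomially in vertical strips. Jensen's formula shows that $L_j'$ and $F$ have $O(\log T)$ zeros with $\beta\geq1/2$ and $|\gamma-T|\leq1$, and the same bound holds for all the non-trivial zeros of $L_j$.

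\begin{lemma}\label{lem:littlewood}
Let $f=L'$ or $f=F$. Then
\[\mathscr{M}_f(\sigma,T)=\frac1T\int_T^{2T}\log|f(\sigma+it)|\,dt+\sigma\log n_f-\log|\omega_f|+O\Big(\frac{\log T}T\Big).\]
\end{lemma}

\begin{proof}
Apply Littlewood's lemma \cite[Sec.~9.9]{Titchmarsh86} to $f(s)n_f^s/\omega_f$, which tends to $1$ exponentially fast as $\mre s\to\infty$. On the horizontal sides its argument is $O(\log T)$, by \cite[Sec.~9.4]{Titchmarsh86}, and decays exponentially. If $T$ or $2T$ is an ordinate of a zero, we move that side slightly.
\end{proof}

The next lemma is proved by Selberg's method \cite{Selberg46}, and close relatives appear in \cite{BH95,Lester14}. Set $X=T^\eta$, where $\eta=\min(c_0/4,1/20)$. Let $w(n)=1$ for $n\leq X$, let $w(n)=\log(X^2/n)/\log X$ for $X<n\leq X^2$, and let $w(n)=0$ otherwise. Define
\[Q_j(s)=\sum_nw(n)a_j(n)n^{-s}.\]
The branch of $\log L_j$ is obtained by horizontal continuation from $+\infty$.

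\begin{lemma}\label{lem:approx}
Let $L=L_j$ and $Q=Q_j$, and set $\Delta_0=\log L-Q$ and $\Delta_1=\Delta_0'/G$.
\begin{enumerate}
\item[(i)] We have $\displaystyle\int_{T/2}^{3T}\big(|\Delta_0(\sigma+it)|+|\Delta_1(\sigma+it)|^{1/2}\big)\,dt\ll Te^{-cK}$.
\item[(ii)] For $t\in[T/2,3T]$ outside a set of measure $O(Te^{-cK})$,
\[\sup_{x\geq\sigma}\big(|\Delta_0(x+it)|+|\Delta_1(x+it)|\big)\ll e^{-cK}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=x+it$ with $x\geq\sigma$ and $t\in[T/2,3T]$. Selberg's identity \cite[Thm.~14.20]{Titchmarsh86}, whose proof applies to $L$ by (b), states that
\[\Delta_0'(s)=\sum_\rho\frac{X^{\rho-s}-X^{2(\rho-s)}}{(\rho-s)^2\log X}+O\big(X^{2-x}T^{-2}\big).\]
The sum runs over the non-trivial zeros of $L$, while the error term accounts for the poles and the trivial zeros.

Call $\rho$ \emph{remote} if $\beta>1/2+1/(2G)$. The term of a zero which is not remote is
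\[\ll X^{\sigma-x}\frac{e^{-\eta K/2}}{(G^{-2}+(t-\gamma)^2)\log X},\]
and the term of a remote zero is
\[\ll X^{\sigma-x}X^{2\beta-1}\min\Big(\frac1{|s-\rho|},\frac1{(t-\gamma)^2\log X}\Big).\]
Since $2\eta\leq c_0/2$, property (c) and partial summation give
\begin{equation}\label{eq:remote}
\sum_{\rho\text{ remote},\ |\gamma|\leq4T}X^{2\beta-1}\ll Te^{-c_0K/4}\log T=TGKe^{-c_0K/4}.
\end{equation}
It follows that $|\Delta_0'(s)|\ll X^{\sigma-x}(E_1(t)+E_2(s))$, where
\[E_2(s)=\sum_{\rho\text{ remote},\ |t-\gamma|\leq1/\log X}\frac{X^{2\beta-1}}{|s-\rho|}\qquad\text{and}\qquad\int_{T/2}^{3T}E_1(t)\,dt\ll TGe^{-cK}.\]
Indeed, each zero with $|\gamma|\leq4T$ contributes $O(Ge^{-\eta K/2}/\log X)$ to the last integral if it is not remote, and $O(X^{2\beta-1})$ if it is. The other zeros contribute $O(X\log T)$ in total.

By \eqref{eq:remote}, $E_2$ vanishes for $t$ outside a set of measure $O(Te^{-cK})$. Chebyshev's inequality for $E_1$ now gives the bound for $\Delta_1$ in (ii). The bound for $\Delta_0$ follows by integration in $x$, since $\int_\sigma^\infty X^{\sigma-x}\,dx=1/\log X\ll1/G$. For (i), we use \eqref{eq:remote} in the same way, along with the estimates
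\[\int_\sigma^\infty\!\!\int_{|t-\gamma|\leq1/\log X}\frac{X^{\sigma-x}}{|s-\rho|}\,dt\,dx\ll\frac1{\log X},\qquad\int_{|t-\gamma|\leq1/\log X}\frac{dt}{|s-\rho|^{1/2}}\ll\frac1{\sqrt{GK}},\]
and the subadditivity of the square root.
\end{proof}

\section{Value distribution on vertical lines and on the torus}\label{sec:values}
We treat the two cases of Theorem~\ref{thm:mean} simultaneously.

\emph{Case} I: $f=L'$. Here $J=1$, and we set
\[W=\frac{L'}{GL},\quad\widetilde Q=\frac{Q'}G,\quad\bc(n)=-\frac{\ba(n)\log n}{Gn^\sigma},\quad V=1,\quad\Phi(z)=\log|z|,\quad\varrho(z)=|z|.\]

\emph{Case} II: $f=F$. We set $W=(\log L_j)_{j=1}^J$, $\widetilde Q=(Q_j)_{j=1}^J$, $\bc(n)=\ba(n)n^{-\sigma}$ and $V=\sqrt{\log G}$. For $z\in\mathbb{C}^J$, and with the convention $z_0=0$, we define
\[\Phi(z)=\log\Big|\sum_{j=0}^Jb_je^{z_j}\Big|,\qquad\varrho(z)=\frac{\big|\sum_{j=0}^Jb_je^{z_j}\big|}{\max_{0\leq j\leq J}|b_je^{z_j}|}.\]

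In both cases $\widetilde Q(\sigma+it)=\sum w(n)\bc(n)n^{-it}$, and the hypothesis of Theorem~\ref{thm:mean} ensures that $V\leq K^2$. We assume this from now on. Let $\mu_T$ be the distribution of $W(\sigma+it)$ for $t$ uniform in $[T,2T]$, and let $\mu$ be the distribution of $\sum_p\sum_k\bc(p^k)\chi(p)^k$ under $m_\infty$. Our goal is to compare the integrals of $\Phi$ with respect to these two measures.

\begin{lemma}\label{lem:geometry}
The function $\Phi$ is harmonic on $\{\varrho>0\}$ and satisfies
\begin{equation}\label{eq:Phibound}
|\Phi(z)|\leq|z|+\log^+(1/\varrho(z))+O(1).
\end{equation}
We have $|\varrho(z)-\varrho(z')|\ll|z-z'|$. Moreover, for $R\geq1$ and $0<\delta\leq1/(4J)$,
\begin{equation}\label{eq:volume}
\vol\{z\in\mathbb{C}^J:|z|\leq R,\ \varrho(z)\leq\delta\}\ll\delta^2R^{2J-1}.
\end{equation}
\end{lemma}

\begin{proof}
Only \eqref{eq:volume} in Case II needs an argument. If $\varrho(z)\leq\delta$, then at least two of the numbers $|b_je^{z_j}|$ are no smaller than $1/(2J)$ times their maximum. One of them has an index $i\geq1$. Hence $|1-\omega e^{-z_i}|\leq2J\delta\leq1/2$, where $\omega$ depends only on the other variables. When these are fixed, $z_i$ is confined to a $2\pi i$-periodic set with area $O(\delta^2)$ per period.
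\end{proof}

From \eqref{eq:rp} and \eqref{eq:variance1} we find that $|\bc(n)|\ll1$ and that
\begin{equation}\label{eq:blocks}
\sum_{x\leq n<x^2}|\bc(n)|^2\ll x^{-1/G},\qquad\sum_n|\bc(n)|^2\ll V^2,\qquad\sum_n|\bc(n)|^2(\log n)^2\ll G^2.
\end{equation}
We also have $\sum_{k\geq2}|\bc(p^k)|\ll r_p^2\log p$, which is square summable over $p$. We may therefore apply Hoeffding's inequality separately to the primes and to the higher prime powers, grouped according to $p$. For any set $\mathscr{N}$ of prime powers and $k\geq1$, this gives
\begin{equation}\label{eq:hoeffding}
\int_{\mathbb{T}^\infty}\Big|\sum_{n\in\mathscr{N}}\bc(n)\chi(n)\Big|^{2k}dm_\infty\leq(Ckv)^k,\qquad v=1+\sum_{p\in\mathscr{N}}|\bc(p)|^2.
\end{equation}
We write $\widehat\mu(u)=\int e^{i\mre\langle z,u\rangle}\,d\mu(z)$.

\begin{lemma}\label{lem:density}
We have $|\widehat\mu(u)|\leq\exp(-c|u|^2/(1+|u|))$. In Case II we also have $|\widehat\mu(u)|\leq\exp(-cV^2|u|^2)$ for $|u|\leq\sqrt G$. Consequently, $\mu$ has a density which is $O(V^{-2J})$, and $\int|\Phi|^k\,d\mu\ll_kV^k$ for every $k\geq1$.
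\end{lemma}

\begin{proof}
The variables $\Xi_p=\mre\langle\sum_k\bc(p^k)\chi(p)^k,u\rangle$ are independent and centered, with variances $\frac12\sum_k|\langle\bc(p^k),u\rangle|^2$. Let $\theta_1=1/4-\theta/2$. Then $|\Xi_p|\ll|u|p^{-\theta_1}$, so that $|\Xi_p|\leq1/2$ for $p>x=(C(1+|u|))^{1/\theta_1}$. We apply the inequality $\cos y\leq1-y^2/3$, valid for $|y|\leq1$, to the difference of two independent copies of $\Xi_p$. This yields
\[|\widehat\mu(u)|\leq\exp\Big(-\frac16\sum_{p>x}|\langle\bc(p),u\rangle|^2\Big).\]
Set $x_1=\max(x,e^G)$. By (d), the primes in $(x_1,x_1^2]$ contribute $\gg|u|^2x_1^{-4/G}$ to the sum. This is $\gg|u|^2/(1+|u|)$, provided that $G_0\geq4/\theta_1$. In Case II and for $|u|\leq\sqrt G$, the primes in $(x,e^G]$ contribute $\gg|u|^2\log G$. Hence $\int|\widehat\mu|\ll V^{-2J}$, which gives the bound for the density.

Now use \eqref{eq:volume} and \eqref{eq:hoeffding}, splitting at $|z|=V\delta^{-1/(2J)}$, to see that $\mu(\varrho\leq\delta)\ll\delta$. The moment bound follows from this, \eqref{eq:Phibound} and \eqref{eq:hoeffding}.
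\end{proof}

We say that a quantity is \emph{negligible} if, for every fixed $A$, it is $O(K^{-A})$ once $K$ is large in terms of $A$. Only finitely many values of $A$ will be needed. Set
\[U=K^{1/2-\varepsilon},\qquad R=VK^\varepsilon,\qquad r=K^{-1/2+2\varepsilon},\qquad\delta=K^{-1/2+3\varepsilon}.\]
In the next proof we truncate exponential series at different points for small and large primes, a device familiar from \cite{Harper13,RS15}.

\begin{lemma}\label{lem:fourier}
The difference $\widehat\mu_T(u)-\widehat\mu(u)$ is negligible, uniformly for $|u|\leq U$. The quantities
\[\mu(|z|>R),\qquad\mu_T(|z|>R),\qquad\frac1T\int_{T/2}^{3T}\big(\Phi(W(\sigma+it))-2R\big)^+dt\]
are also negligible.
\end{lemma}

\begin{proof}
Let $Y=\exp(GK^\varepsilon)$ and $P(t)=\sum_{n\leq Y}\bc(n)n^{-it}$. Note that $Y\leq X$, and that $\sum_{n>Y}|\bc(n)|^2\ll\exp(-K^\varepsilon)$ by \eqref{eq:blocks}. By \eqref{eq:transfer}, the mean square of $\widetilde Q(\sigma+it)-P(t)$ is negligible. Together with Lemma~\ref{lem:approx}~(ii), this shows that $W(\sigma+it)-P(t)$ is negligible outside a negligible proportion of $t$. Since $Y=T^{K^{\varepsilon-1}}$, we get from \eqref{eq:transfer} and \eqref{eq:hoeffding} that the mean of $|P|^{2k}$ is $O_k(V^{2k})$ for each fixed $k$. This proves the two tail estimates.

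In Case II we have $\Phi(W)\leq|W|+O(1)$. In Case I we have
\[\Phi(W)\leq\log(1+|W|)\leq|P|+|\widetilde Q-P|+|W-\widetilde Q|^{1/2}.\]
In either case, Lemma~\ref{lem:approx}~(i) shows that $\Phi(W)$ is at most $|P|+O(1)$ plus a non-negative function with negligible mean. The third estimate thus follows from the moments of $P$.

To compare the Fourier transforms, we may truncate both series at $n\leq Y$. Set $Y_1=\exp(G/K^5)$ and write $\mre\langle P,u\rangle=S_1+S_2$, where $S_1$ consists of the terms with $n\leq Y_1$. If $Y_1<2$, then $S_1$ is simply omitted. By \eqref{eq:blocks}, the quantities $v$ in \eqref{eq:hoeffding} for the two parts satisfy $v_1\ll V^2\leq K^4$ and $v_2\ll\log K$. Let $k_1=\lceil K^5\rceil$ and $k_2=\lceil K^{1-3\varepsilon/2}\rceil$, so that $|u|^2v_i=o(k_i)$ as $K\to\infty$. If $E_k(x)$ denotes the Taylor polynomial of $e^{ix}$ of degree $k-1$, then
\[\big|e^{i(S_1+S_2)}-E_{k_1}(S_1)E_{k_2}(S_2)\big|\leq e_1+e_2+e_1e_2,\qquad e_i=\frac{|S_i|^{k_i}}{k_i!}.\]
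On $\mathbb{T}^\infty$, the mean of $e_i^2$ is at most $(Ck_i|u|^2v_i)^{k_i}/(k_i!)^2\leq e^{-2k_i}$ by \eqref{eq:hoeffding}.

It remains to check that \eqref{eq:transfer} applies to $e_1^2$, to $e_2^2$ and to $E_{k_1}(S_1)E_{k_2}(S_2)$. The lengths and the coefficient sums of these polynomials are at most $(CKY_1)^{2k_1}(CKY)^{2k_2}$. The first factor is present only if $K^5\ll G$, and then it is $\exp(O(G\log K))$. The second factor is $\exp(O(GK^{1-\varepsilon/2}))$. Since $\log T=GK$, the product is less than $T^{1/4}$ for large $K$.
\end{proof}

Fix a non-negative radial Schwartz function $\Theta$ on $\mathbb{C}^J$ with integral $1$, whose Fourier transform is supported in the unit ball. Let $\Theta_U(z)=U^{2J}\Theta(Uz)$. We will think of
\[\Omega=\{z\in\mathbb{C}^J:|z|\leq R,\ \varrho(z)\geq\delta\}\]
as the set of regular values. By Lemma~\ref{lem:geometry},
\begin{equation}\label{eq:nearOmega}
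\operatorname{dist}(z,\Omega)\leq r\quad\implies\quad|z|\leq2R,\quad\varrho(z)\geq\delta/2,\quad|\Phi(z)|\leq2R.
\end{equation}

\begin{lemma}\label{lem:regular}
The function $\Theta_U\ast(\mu_T-\mu)$ is uniformly negligible, and
\[\mu_T(\Omega^c)+\mu(\Omega^c)\ll V^{-1}K^{-1+O(\varepsilon)}.\]
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:fourier} by Fourier inversion. By Lemma~\ref{lem:density}, we then have $\Theta_U\ast\mu_T\ll V^{-2J}$. As $\Theta$ is real analytic, it has a positive integral over the unit ball. Hence the $\mu_T$-measure of any Borel set is $O(V^{-2J})$ times the volume of its $1/U$-neighborhood, and the same is true for $\mu$. By Lemma~\ref{lem:geometry}, both measures of $\{|z|\leq R,\ \varrho(z)<\delta\}$ are therefore
\[\ll V^{-2J}\delta^2R^{2J-1}=V^{-1}K^{-1+O(\varepsilon)}.\]
The set $\{|z|>R\}$ was handled in Lemma~\ref{lem:fourier}.
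\end{proof}

\section{Small values and a stopping time argument}\label{sec:stopping}
Let $\mathscr{P}_y(t)=y/(\pi(y^2+t^2))$ denote the Poisson kernel. Given a number $y_\ast$ of the form $2^{-k}T$ with $k\geq0$, we write $\mathscr{Y}=\{y_\ast,y_\ast/2,y_\ast/4,\ldots\}$.

\begin{lemma}\label{lem:stopping}
Let $M$ be a positive, continuous and non-decreasing function on $[0,\infty)$ such that $M(2y)\leq\sqrt2M(y)$. Let $g,h\in L^1(\mathbb{R})$ be non-negative, with $g$ supported in $[T,2T]$. For $y\in\mathscr{Y}$, set
\[B_y=\big\{t\in[T,2T]:\mathscr{P}_y\ast g(t)>\mathscr{P}_y\ast h(t)+M(y)/10\big\}.\]
Suppose that $B_{y_\ast}$ is empty. Then, for every $y_0>0$ and with an absolute implied constant,
\[\int_T^{2T}\big(g-M(0)\big)^+dt\ll\|h\|_{L^1}+M(y_0)\Big|\bigcup_{y<y_0}B_y\Big|+\sum_{y\geq y_0}M(y)|B_y|.\]
\end{lemma}

\begin{proof}
Consider the intervals $I$ with $|I|\in\mathscr{Y}$ which arise from $[T,2T]$ by repeated bisection. We say that $I$ is \emph{heavy} if $\int_Ig>|I|M(|I|)$. By Lebesgue's differentiation theorem, $g\leq M(0)$ almost everywhere outside the heavy intervals. It is therefore enough to estimate the sum of $\int_Ig$ over the maximal heavy intervals, and these are disjoint.

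If $I$ is heavy of length $y$ and $t\in I\setminus B_y$, then
\[\frac1{2\pi y}\int_Ig\leq\mathscr{P}_y\ast g(t)\leq\mathscr{P}_y\ast h(t)+\frac1{10y}\int_Ig,\]
and consequently
\begin{equation}\label{eq:heavy}
\mathscr{P}_y\ast h(t)\geq\frac1{20y}\int_Ig\geq\frac{M(y)}{20}.
\end{equation}
For $y=y_\ast$ this holds throughout $I$. Integrating over $I$, we find that the heavy intervals of length $y_\ast$ contribute at most $20\|h\|_{L^1}$.

Every other maximal heavy interval has a parent which is not heavy, so that $\int_Ig\leq3|I|M(|I|)$. Those which are contained in $B_{|I|}$ are accounted for by the last two terms of the desired estimate.

Each remaining interval $I$, say of length $y$, contains a point $t$ at which \eqref{eq:heavy} holds. Since $\mathscr{P}_y\ll y^{-1}\sum_{k\geq0}4^{-k}\mathbf{1}_{[-2^ky,2^ky]}$, there is $k\geq0$ such that the interval $I^\ast=[t-2^ky,t+2^ky]\supseteq I$ satisfies
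\[\int_{I^\ast}h\gg2^{3k/2}yM(y)\gg|I^\ast|M(|I^\ast|).\]
Take any finite collection of these $I$. Vitali's covering lemma provides disjoint intervals $I_i^\ast$ such that each $I^\ast$ is contained in the triple of some $I_i^\ast$ with $|I_i^\ast|\geq|I^\ast|$. As the intervals $I$ are disjoint,
\[\sum_I|I|M(|I|)\leq3\sum_i|I_i^\ast|M(|I_i^\ast|)\ll\|h\|_{L^1}.\qedhere\]
\end{proof}

We can now show that the logarithmic singularities of $\Phi$ carry very little mass.

\begin{lemma}\label{lem:integrable}
Suppose that $G\geq2G_0$. There is a constant $C_2$ such that
\[\int\big(|\Phi|-C_2R\big)^+d\mu_T\ll K^{-1+O(\varepsilon)}.\]
\end{lemma}

\begin{proof}
Set $H=L'e^{-Q}/G$ in Case I and $H=F$ in Case II. The factor $e^{-Q}$ allows us to work with a function that has no poles at the zeros of $L$. We have
\[\log|H|=\Phi(W)+D,\]
where $D=\mre(\log L-Q)$ in Case I and $D=0$ in Case II. Define
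\[g(t)=\mathbf{1}_{[T,2T]}(t)\log^-|H(\sigma+it)|,\qquad h(t)=\mathbf{1}_{[T/2,3T]}(t)\big(\log|H(\sigma+it)|-2R\big)^+.\]
By Lemma~\ref{lem:approx}~(i) and Lemma~\ref{lem:fourier}, $\|h\|_{L^1}/T$ is negligible. By the same two results, it suffices to prove that $\int(g-C_2R)^+dt\ll TK^{-1+O(\varepsilon)}$.

Choose a constant $y_1\geq1$ so large that $|H(\sigma+y_1+it)|\gg1/G$ for all $t$. We cancel the poles $\rho$ of $H$ on $\mre s=1$ by multiplying with the factors $(s-\rho)/(s+\overline\rho)$. The result is analytic and of polynomial growth in $\mre s\geq\sigma$, so its logarithmic modulus is majorized by the Poisson integral of its values on $\mre s=\sigma$. These values are at most $2R+h-g$ on $[T/2,3T]$, and at most $C(X^2+\log(2+|t|))$ elsewhere. Hence
\begin{equation}\label{eq:poisson}
\mathscr{P}_y\ast g(t)\leq\mathscr{P}_y\ast h(t)+2R-\log|H(\sigma+y+it)|+O(1)
\end{equation}
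for $t\in[T,2T]$ and $0<y\leq y_1$.

Let $G_y$, $K_y$, $V_y$, $W_y$ and $\Omega_y$ denote the objects associated with the abscissa $\sigma+y$. Thus $K_y=K+y\log T$ and $G_y=GK/K_y$. Since $\log G\leq\log G_y+\log K_y$, we have
\begin{equation}\label{eq:Vy}
V_y\leq V\ll V_yK_y^\varepsilon.
\end{equation}
Choose $y_\ast=2^{-k}T$ with $1/(4G_0)<y_\ast\leq1/(2G_0)$. For $y\leq y_\ast$ we then have $G_y\geq G_0$, so all our previous results are available at $\sigma+y$. We will apply Lemma~\ref{lem:stopping} to $g$ and $C_1h$, with
\[M(y)=C_2VK_y^\varepsilon\qquad\text{and}\qquad y_0=\frac1{GK^3},\]
where $C_1$ and then $C_2$ are chosen large. There are three ranges of $y$ to consider.

First, $\mathscr{P}_{y_\ast}\asymp\mathscr{P}_{y_1}$, so \eqref{eq:poisson} with $y=y_1$ gives
\[\mathscr{P}_{y_\ast}\ast g\leq C_1\mathscr{P}_{y_\ast}\ast h+O(R+\log G)\]
on $[T,2T]$. As $K_{y_\ast}\gg\log T\geq G$, the set $B_{y_\ast}$ is empty if $C_2$ is large enough.

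Next, let $y_0\leq y<y_\ast$. We apply Lemma~\ref{lem:approx}~(ii) and Lemma~\ref{lem:regular} at the abscissa $\sigma+y$. Outside a set of $t$ of measure $O(TV_y^{-1}K_y^{-1+O(\varepsilon)})$, we have $W_y\in\Omega_y$ and $|D|\leq1$ at the point $\sigma+y+it$. Note that $W=W_yK/K_y$ in Case I and that $W=W_y$ in Case II. For such $t$ we get from \eqref{eq:nearOmega} that
\[\log|H(\sigma+y+it)|\geq-2V_yK_y^\varepsilon-\log K_y-1\geq-3VK_y^\varepsilon,\]
and hence $t\notin B_y$ by \eqref{eq:poisson}. In view of \eqref{eq:Vy}, it follows that $M(y)|B_y|\ll TK_y^{-1+O(\varepsilon)}$. There are $O(\log K)$ dyadic values of $y$ between $y_0$ and $1/G$, and beyond these $K_y$ grows geometrically. Therefore
\[\sum_{y\geq y_0}M(y)|B_y|\ll TK^{-1+O(\varepsilon)}.\]

Finally, we treat all $y<y_0$ at once. Discard the $t$ for which $W(\sigma+it)\notin\Omega$, the exceptional sets of Lemma~\ref{lem:approx}~(ii), and the $t$ for which
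\[\int_0^{y_0}|\widetilde Q'(\sigma+x+it)|\,dx>r/2.\]
By \eqref{eq:transfer} and \eqref{eq:blocks}, the mean square of $\widetilde Q'$ on each line $\mre s\geq\sigma$ is $O(G^2)$. The last set thus has measure $O(Tr^{-2}y_0^2G^2)=O(TK^{-5})$, and in total we have discarded a set of measure $O(TV^{-1}K^{-1+O(\varepsilon)})$. For the remaining $t$ and every $y<y_0$, the point $W(\sigma+y+it)$ lies within distance $r$ of $\Omega$. Hence $\log|H(\sigma+y+it)|\geq-2R-1$ by \eqref{eq:nearOmega}, and $t\notin B_y$ by \eqref{eq:poisson}. Since $M(y_0)\ll VK^\varepsilon$ and $M(0)=C_2R$, Lemma~\ref{lem:stopping} gives the required estimate.
\end{proof}

\section{The mean counting function}\label{sec:mean}
It remains to integrate $\Phi$ over the regular values. Here we use that a harmonic function is reproduced by a radial kernel, so that smoothing at the scale $1/U$ costs essentially nothing on $\Omega$.

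\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Let $\Psi(z)=\Phi(z)$ if $|z|\leq2R$ and $|\Phi(z)|\leq2R$, and let $\Psi(z)=0$ otherwise. By \eqref{eq:nearOmega}, $\Psi$ is harmonic and equal to $\Phi$ in the ball of radius $r$ about any point of $\Omega$. Since $rU=K^\varepsilon$, the integral of $\Theta_U$ over $|z|>r$ is negligible. The mean value property therefore shows that $\Psi\ast\Theta_U-\Phi$ is uniformly negligible on $\Omega$. We also have $|\Psi\ast\Theta_U|\leq2R$ everywhere.

For $\nu=\mu_T$ and for $\nu=\mu$, we conclude that
\[\Big|\int\Phi\,d\nu-\int\Psi\ast\Theta_U\,d\nu\Big|\ll K^{-1}+R\,\nu(\Omega^c)+\int\big(|\Phi|-C_2R\big)^+d\nu\ll K^{-1+O(\varepsilon)}.\]
In the final step we used Lemma~\ref{lem:regular}, together with Lemma~\ref{lem:integrable} for $\mu_T$ and the moment bounds of Lemma~\ref{lem:density} for $\mu$. Furthermore,
\[\Big|\int\Psi\ast\Theta_U\,d(\mu_T-\mu)\Big|\leq\|\Psi\|_{L^1}\|\Theta_U\ast(\mu_T-\mu)\|_{L^\infty}\]
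is negligible by Lemma~\ref{lem:regular}, because $\|\Psi\|_{L^1}\ll R^{2J+1}$. Hence
\begin{equation}\label{eq:comparison}
\int\Phi\,d\mu_T=\int\Phi\,d\mu+O(K^{-1+O(\varepsilon)}).
\end{equation}

In Case II, the two integrals in \eqref{eq:comparison} are the mean of $\log|F(\sigma+it)|$ over $[T,2T]$ and $\mathscr{J}_F(\sigma)$. In Case I we write $\log|L'|=\log G+\log|L|+\Phi(W)$. The mean of $\log|L(\sigma+it)|$ is $O(e^{-cK})$, by Lemma~\ref{lem:approx}~(i) and termwise integration of $Q$, while $\log|L_\chi(\sigma)|$ has mean $0$ on $\mathbb{T}^\infty$. In particular,
\begin{equation}\label{eq:JL}
\mathscr{J}_{L'}(\sigma)=\log G+\int\Phi\,d\mu.
\end{equation}
In both cases, we complete the proof by applying Lemma~\ref{lem:littlewood} and renaming $\varepsilon$.
\end{proof}

\section{The Jessen function near the critical line}\label{sec:jessen}
The two lemmas of this section concern only the torus, and they hold for all sufficiently large $G$. Related computations can be found in \cite{LL24,Lester14}.

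\begin{lemma}\label{lem:JL}
There is a constant $C_L$ such that $\mathscr{J}_{L'}(\sigma)=\log G+C_L+O(G^{-1/3})$.
\end{lemma}

\begin{proof}
We are in Case I, and the variables $\Xi_p$ from the proof of Lemma~\ref{lem:density} are $O(|u|G^{-1}r_p\log p)$. For $|u|\leq G^{1/4}$, Taylor expansion of each factor of $\widehat\mu$, together with \eqref{eq:rp} and \eqref{eq:variance1}, gives
\[\widehat\mu(u)=\exp\Big(-\frac{|u|^2}4\sum_n|\bc(n)|^2+O(|u|^3G^{-3})\Big)=e^{-\xi_1|u|^2/16}\big(1+O(G^{-1/2})\big).\]
Larger $u$ are controlled by Lemma~\ref{lem:density}. By Fourier inversion, the density of $\mu$ differs from a fixed Gaussian density by $O(G^{-1/2})$, uniformly in $\mathbb{C}$. We use this to integrate $\log|z|$ over $|z|\leq\log G$. The remaining integral is $O(G^{-1})$ for both measures, since $\mu(|z|>\log G)\ll\exp(-c(\log G)^2)$ by \eqref{eq:hoeffding}. Now apply \eqref{eq:JL}.
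\end{proof}

\begin{lemma}\label{lem:JF}
Let $V=\sqrt{\log G}$. Uniformly for $1/2\leq\lambda\leq2$,
\[\mathscr{J}_F\Big(\frac12+\frac1G\Big)-\mathscr{J}_F\Big(\frac12+\frac\lambda G\Big)=\frac{\mathfrak{m}\log\lambda}{2V}+O(V^{-2+\varepsilon}).\]
\end{lemma}

\begin{proof}
We are in Case II. Let $\mu$ and $\mu'$ be the measures associated with the two abscissas. With $\tau=\alpha_pp^{-\sigma}$, the factor of $\widehat\mu(u)$ at a prime with $\alpha_p>0$ is
\[\int_0^{2\pi}\exp\Big(i\sum_{k\geq1}\tau^k\mre\big(\beta_ke^{ikx}\big)\Big)\frac{dx}{2\pi},\qquad\beta_k=\frac{\langle\ba(p^k),u\rangle}{\alpha_p^k}=O(|u|).\]
Fix $2^{\theta-1/2}<\tau_0<1$. This expression is analytic in $|\tau|\leq\tau_0$, and it equals $1+O(|u|^2)$ there when $|u|\leq1$. If $|u|\leq u_0$ for a small constant $u_0$, its logarithm is therefore $-\frac14|\beta_1|^2\tau^2$ plus a power series in $\tau$, starting at $\tau^3$, whose $k$th coefficient is $O(|u|^2\tau_0^{-k})$. By \eqref{eq:rp}, the sum of these remainders over $p$ is $O(|u|^2)$, and so is its derivative in $\sigma$. From \eqref{eq:variance0} we obtain
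\[\log\widehat\mu(u)=-\mathfrak{q}(u)\log G+\ell(u)+O(|u|^2G^{-1/2}),\qquad|u|\leq u_0,\]
where $\ell(u)=O(|u|^2)$ does not depend on $G$. Hence, for $|v|\leq u_0V$,
\[\widehat\mu(v/V)-\widehat{\mu'}(v/V)=-\frac{\log\lambda}{V^2}\,\mathfrak{q}(v)e^{-\mathfrak{q}(v)}+O\big(V^{-4}e^{-\mathfrak{q}(v)/2}\big).\]
The integrals of $|\widehat\mu|$ and $|\widehat{\mu'}|$ over $|u|>u_0$ are $O(G^{-c})$, by Lemma~\ref{lem:density}.

Let $\Gamma_t$ be the Gaussian density on $\mathbb{C}^J$ with Fourier transform $e^{-t\mathfrak{q}}$, and let $\dot\Gamma$ be its derivative in $t$ at $t=1$. By Fourier inversion, the densities of $z/V$ under $\mu$ and $\mu'$ differ by
\begin{equation}\label{eq:densitydiff}
V^{-2}(\log\lambda)\,\dot\Gamma(x)+O(V^{-4}),
\end{equation}
uniformly for $x\in\mathbb{C}^J$. Set $m(x)=\max_{j\,:\,b_j\neq0}\mre x_j$, where $x_0=0$. Then $\Phi(z)=m(z)+O(1+\log^+(1/\varrho(z)))$, so \eqref{eq:volume} yields
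\[\int_{|x|\leq V^\varepsilon}|\Phi(Vx)-Vm(x)|\,dx\ll V^{2J\varepsilon}.\]
We integrate $\Phi(Vx)$ against \eqref{eq:densitydiff} over $|x|\leq V^\varepsilon$. The integrals of $|\Phi|$ over $|z|>V^{1+\varepsilon}$ with respect to $\mu$ and $\mu'$ are $O(V^{-2})$, by \eqref{eq:hoeffding} and Lemma~\ref{lem:density}. As $\dot\Gamma$ decays rapidly, we find that
\[\int\Phi\,d\mu-\int\Phi\,d\mu'=\frac{\log\lambda}V\int m(x)\dot\Gamma(x)\,dx+O(V^{-2+O(\varepsilon)}).\]
By homogeneity, $\int m\Gamma_t=\mathfrak{m}\sqrt t$. The last integral is therefore $\mathfrak{m}/2$, and it remains to rename $\varepsilon$.
\end{proof}

We pass from the weighted to the unweighted counting function by convexity. Since $N_f(x,T)$ is non-increasing in $x$, we have for $0<\vartheta\leq1/2$ that
\begin{equation}\label{eq:sandwich}
\mathscr{M}_f(\sigma,T)-\mathscr{M}_f\Big(\sigma+\frac\vartheta G,T\Big)\leq\frac{2\pi\vartheta}{TG}N_f(\sigma,T)\leq\mathscr{M}_f\Big(\sigma-\frac\vartheta G,T\Big)-\mathscr{M}_f(\sigma,T).
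\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:derivative}]
Let $E=G^{-1/3}+K^{-2/3}$. By Theorem~\ref{thm:mean} and Lemma~\ref{lem:JL},
\[\mathscr{M}_{L'}\Big(\frac12+\frac1G,T\Big)-\mathscr{M}_{L'}\Big(\frac12+\frac\lambda G,T\Big)=\log\lambda+O(E)\]
for $1/2\leq\lambda\leq2$. Taking $\lambda=1\pm\vartheta$, we see that both sides of \eqref{eq:sandwich} are $\vartheta+O(\vartheta^2+E)$. We choose $\vartheta=\sqrt E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hejhal}]
We have $K\geq(\log\log T)^\kappa\geq V^{2\kappa}$, so Theorem~\ref{thm:mean} applies. Since $2\kappa>1$, we can choose $\varepsilon>0$ and $\delta>0$ so that $K^{-1+\varepsilon}+V^{-2+\varepsilon}\ll V^{-1-4\delta}$. By Lemma~\ref{lem:JF}, both sides of \eqref{eq:sandwich} are then equal to
\[\frac{\mathfrak{m}}{2V}\big(\vartheta+O(\vartheta^2+V^{-4\delta})\big).\]
We choose $\vartheta=V^{-2\delta}=(\log G)^{-\delta}$.
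\end{proof}

\section{Concluding remarks and further work}\label{sec:further}

\subsection{The mean counting function on the critical line}
In \cite{BP21}, the weight attached to a zero is its distance to the boundary of the half-plane. The corresponding quantity for $F$ was studied by Selberg \cite{Selberg92}, see also \cite{Hejhal00}. We can evaluate it with no averaging over the coefficients.

\begin{corollary}
For every $F$ as in \eqref{eq:F},
\[\sum_{\substack{\beta>1/2\\ T<\gamma\leq2T}}\Big(\beta-\frac12\Big)=\frac{\mathfrak{m}}{2\pi}T\sqrt{\log\log T}+O\big(T(\log\log T)^{1/4}\big).\]
\end{corollary}

\begin{proof}
Summing Lemma~\ref{lem:JF} with $\lambda=2$ over $G,G/2,G/4,\ldots$, we find that $\mathscr{J}_F(\sigma)=\mathfrak{m}V+O(V^\varepsilon)$. Apply Theorem~\ref{thm:mean} with $K=(\log\log T)^{1/4}$. Since $N_F(1/2,T)\ll T\log T$, we have $\mathscr{M}_F(1/2,T)=\mathscr{M}_F(\sigma,T)+O(K)$.
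\end{proof}

\subsection{Weaker density estimates}
Property (c) was used only to obtain \eqref{eq:remote}. If the factor $\log T$ in (c) is replaced by a fixed power of $\log T$, as in \cite{LL24}, then Lemma~\ref{lem:approx} remains valid for $K\geq C\log\log T$. All other arguments are unchanged. Hence Theorem~\ref{thm:hejhal} holds for $\kappa>1$ under this weaker hypothesis, which still covers the range \eqref{eq:hejhalrange}.

\subsection{The microscopic scale}
Corollary~\ref{cor:proportion} settles the part of Soundararajan's conjecture which concerns $K\to\infty$. It does not show that the upper and lower limits agree for a fixed $K$. That question is expected to depend on the local statistics of the zeros of $\zeta$.

\begin{problem}
Does $N_{\zeta'}(1/2+K/\log T,T)/(T\log T)$ converge for every fixed $K>0$?
\end{problem}

For linear combinations, Theorem~\ref{thm:hejhal} does not reach the end of the mesoscopic range. Property (c) permits each $L_j$ to have $Te^{-c_0K}\log T$ zeros to the right of $\sigma$, and this exceeds the main term when $K=o(\log\log\log T)$. Some additional hypothesis therefore seems to be needed.

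\begin{problem}
Suppose that $L_1,\ldots,L_J$ satisfy the Riemann hypothesis. Does the asymptotic formula of Theorem~\ref{thm:hejhal} hold whenever $G\to\infty$ and $K\to\infty$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Berndt70} B.~C. Berndt, \emph{The number of zeros for $\zeta^{(k)}(s)$}, J. London Math. Soc. (2) \textbf{2} (1970), 577--580.

\bibitem{BH95} E.~Bombieri and D.~A. Hejhal, \emph{On the distribution of zeros of linear combinations of Euler products}, Duke Math. J. \textbf{80} (1995), 821--862.

\bibitem{BJ48} V.~Borchsenius and B.~Jessen, \emph{Mean motions and values of the Riemann zeta function}, Acta Math. \textbf{80} (1948), 97--166.

\bibitem{BP21} O.~F. Brevig and K.-M. Perfekt, \emph{A mean counting function for Dirichlet series and compact composition operators}, Adv. Math. \textbf{385} (2021), Paper No.~107775.

\bibitem{CG90} J.~B. Conrey and A.~Ghosh, \emph{Zeros of derivatives of the Riemann zeta-function near the critical line}, Analytic number theory (Allerton Park, IL, 1989), Progr. Math., vol.~85, Birkh\"auser, 1990, pp.~95--110.

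\bibitem{Fujii74} A.~Fujii, \emph{On the zeros of Dirichlet $L$-functions. I}, Trans. Amer. Math. Soc. \textbf{196} (1974), 225--235.

\bibitem{Guo96} C.~R. Guo, \emph{On the zeros of the derivative of the Riemann zeta function}, Proc. London Math. Soc. (3) \textbf{72} (1996), 28--62.

\bibitem{HL18} J.~Ha and Y.~Lee, \emph{The $a$-values of the Riemann zeta function near the critical line}, J. Math. Anal. Appl. \textbf{464} (2018), 838--863.

\bibitem{Harper13} A.~J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.

\bibitem{Hejhal00} D.~A. Hejhal, \emph{On a result of Selberg concerning zeros of linear combinations of $L$-functions}, Internat. Math. Res. Notices (2000), no.~11, 551--577.

\bibitem{JT45} B.~Jessen and H.~Tornehave, \emph{Mean motions and zeros of almost periodic functions}, Acta Math. \textbf{77} (1945), 137--279.

\bibitem{LL24} Y.~Lamzouri and Y.~Lee, \emph{The number of zeros of linear combinations of $L$-functions near the critical line}, J. Anal. Math. \textbf{152} (2024).

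\bibitem{LLR19} Y.~Lamzouri, S.~Lester, and M.~Radziwi\l\l, \emph{Discrepancy bounds for the distribution of the Riemann zeta-function and applications}, J. Anal. Math. \textbf{139} (2019), 453--494.

\bibitem{Lester14} S.~J. Lester, \emph{On the distribution of the zeros of the derivative of the Riemann zeta-function}, Math. Proc. Cambridge Philos. Soc. \textbf{157} (2014), 425--442.

\bibitem{LM74} N.~Levinson and H.~L. Montgomery, \emph{Zeros of the derivatives of the Riemann zeta-function}, Acta Math. \textbf{133} (1974), 49--65.

\bibitem{Mezzadri03} F.~Mezzadri, \emph{Random matrix theory and the zeros of $\zeta'(s)$}, J. Phys. A \textbf{36} (2003), 2945--2962.

\bibitem{RS15} M.~Radziwi\l\l{} and K.~Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. \textbf{202} (2015), 1029--1068.

\bibitem{Selberg46} A.~Selberg, \emph{Contributions to the theory of the Riemann zeta-function}, Arch. Math. Naturvid. \textbf{48} (1946), no.~5, 89--155.

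\bibitem{Selberg92} A.~Selberg, \emph{Old and new conjectures and results about a class of Dirichlet series}, Proceedings of the Amalfi Conference on Analytic Number Theory (Maiori, 1989), Univ. Salerno, 1992, pp.~367--385.

\bibitem{Sound98} K.~Soundararajan, \emph{The horizontal distribution of zeros of $\zeta'(s)$}, Duke Math. J. \textbf{91} (1998), 33--59.

\bibitem{Titchmarsh86} E.~C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, second ed., revised by D.~R. Heath-Brown, Oxford University Press, 1986.

\end{thebibliography}
\end{document}
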